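\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calU}{\mathcal U}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Direction of vorticity near a no-slip boundary]{Direction of vorticity and regularity near a no-slip boundary for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Constantin--Fefferman regularity criterion for the three-dimensional Navier--Stokes equations with the no-slip condition, in smooth bounded domains and in the half-space. If the direction of vorticity, taken up to sign, has some modulus of continuity in the region of large vorticity, then no singularity forms, in the interior or on the boundary. The modulus is arbitrary, and no Type I assumption is made. The criterion is local. We also show that confining the large vorticity to a double cone of any aperture gives scale-invariant bounds up to the boundary.

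\medskip
\noindent 2020 {\em Mathematics Subject Classification.} Primary 35Q30; secondary 35B65, 76D03.

\noindent {\em Keywords and phrases.} Navier--Stokes equations, direction of vorticity, no-slip condition, boundary regularity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be a bounded domain in $\R^3$ with smooth boundary, or the half-space $\R^3_+$. We study the Navier--Stokes equations
\begin{equation}\label{NS}
u_t-\Delta u+(u\cdot\na)u+\na p=0,\qquad \dv u=0\quad\text{in }\Om\times(0,T)
\end{equation}
with the no-slip condition
\begin{equation}\label{BC}
u=0\quad\text{on }\pa\Om\times(0,T).
\end{equation}
Write $\om=\curl u$, and $\xi=\om/|\om|$ where $\om\neq0$. Our question is whether a singularity can form while the vortex lines stay aligned, in the sense that
\begin{equation}\label{CF}
|\xi(x,t)\times\xi(y,t)|\le\eta(|x-y|)\qquad\text{whenever }|\om(x,t)|>M\text{ and }|\om(y,t)|>M.
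\end{equation}
Here $M$ is a constant and $\eta(r)\to0$ as $r\to0$. The left side is the sine of the angle between the two vectors, so \eqref{CF} allows antiparallel vortices.

In $\R^3$, Constantin and Fefferman \cite{CF} proved that \eqref{CF} with $\eta(r)=cr$ implies regularity. Beir\~ao da Veiga and Berselli relaxed this to $\eta(r)=cr^{1/2}$ in \cite{BB02}, and treated bounded domains with a slip condition in \cite{BB09}. More recently Lei, Ren and Tian \cite{LRT} showed that interior regularity already follows if the large vorticity lies in a double cone.

These proofs use the vorticity equation. Under \eqref{BC} the wall produces vorticity at a rate given by the tangential gradient of the pressure, and \eqref{CF} says nothing about this rate. Beir\~ao da Veiga \cite{BdV} estimated the stretching term for \eqref{BC}, and left the control of the boundary term, and with it the criterion, as an open problem. Giga, Hsu and Maekawa \cite{GHM} and Barker and Prange \cite{BP} proved regularity in the half-space under continuous alignment, following the approach of Giga and Miura \cite{GM}, but they assume in addition that a possible blow-up is of Type I. As far as we know, the problem without such an assumption has remained open even for $\eta(r)=cr$ in the half-space.

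We solve it for every modulus. By a strong solution on $[0,T)$ we mean a solution in $C([0,T);H^1_0)\cap L^2_{\rm loc}([0,T);H^2)$. Such a solution is smooth in $\overline\Om\times(0,T)$.

\begin{theo}\label{thm-global}
Let $T<\infty$ and let $u$ be a strong solution of \eqref{NS}--\eqref{BC} on $[0,T)$. Suppose that \eqref{CF} holds for $x,y\in\Om$ and $0<t<T$, with some $M>0$ and some $\eta$ satisfying $\eta(r)\to0$ as $r\to0$. Then $u$ extends as a strong solution beyond $T$.
\end{theo}

\begin{rem}
By weak--strong uniqueness, a Leray--Hopf solution with initial value in $H^1_0$ that satisfies \eqref{CF} is smooth in $\overline\Om\times(0,T]$.
\end{rem}

Theorem \ref{thm-global} is a consequence of a local statement. For $x\in\overline\Om$ put
\[
\Om_r(x)=\Om\cap B_r(x),\qquad Q_r(x,t)=\Om_r(x)\times(t-r^2,t).
\]

\begin{defin}\label{def-local}
Let $x_0\in\overline\Om$. A pair $(u,p)$ is a local solution at $(x_0,T)$ if, for some $R_0>0$, it is smooth in $(\overline\Om\cap B_{R_0}(x_0))\times(T-R_0^2,T)$, satisfies \eqref{NS}--\eqref{BC} there, and
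\[
u\in L^\infty_tL^2_x\cap L^2_tH^1_x(Q_{R_0}(x_0,T)),\qquad p\in L^{5/3}(Q_{R_0}(x_0,T)).
\]
A point $x\in\overline\Om\cap B_{R_0}(x_0)$ is regular if $u$ is bounded in $Q_r(x,T)$ for some $r>0$.
\end{defin}

The oscillation of the vortex lines at $(x_0,T)$ is measured by
\[
\Theta=\lim_{R\to0}\ \sup\ |\xi(x,t)\times\xi(y,t)|.
\]
The supremum is over $(x,t),(y,t)\in Q_R(x_0,T)$ with $|\om(x,t)|>1/R$ and $|\om(y,t)|>1/R$, and it is zero if there are no such points. Clearly $0\le\Theta\le1$, and \eqref{CF} implies $\Theta=0$.

\begin{theo}\label{thm-local}
Let $(u,p)$ be a local solution at $(x_0,T)$. If $\Theta=0$, then $x_0$ is regular.
\end{theo}

\begin{rem}\label{rem-example}
For $x_0\in\pa\Om$ one cannot conclude that $\om$ is bounded. The shear flow of Seregin and \v Sver\'ak \cite{SS} gives a local solution with constant $\xi$ and unbounded $\om$. We check this in Appendix \ref{app}.
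\end{rem}

The main step toward Theorem \ref{thm-local} is to derive the Type I bound that earlier work assumed. Much less than alignment is needed for this. Let $(p)_r(t)$ be the mean of $p(\cdot,t)$ over $\Om_r(x_0)$, and set
\begin{gather*}
\calE(r)=\frac1r\sup_{T-r^2<t<T}\int_{\Om_r(x_0)}|u|^2\,dx+\frac1r\int_{Q_r(x_0,T)}|\na u|^2\,dxdt,\\
\calP(r)=\Big(\frac1{r^2}\int_{Q_r(x_0,T)}|p-(p)_r|^{3/2}\,dxdt\Big)^{2/3}.
\end{gather*}

\begin{theo}\label{thm-cone}
Let $(u,p)$ be a local solution at $(x_0,T)$. If $\Theta<1$, then there are $K,R_1>0$ such that for $0<r\le R_1$
\begin{align}
\sup_{T-R_1^2<t<T}\ \frac1r\int_{\Om_r(x_0)}|\om(x,t)|\,dx&\le K,\label{flux}\\
\calE(r)+\calP(r)&\le K.\label{typeI}
\end{align}
\end{theo}

\begin{rem}
At interior points, a double cone condition gives regularity by \cite{LRT}. What is new in the theorems above is the case of boundary points. We have not been able to decide whether $\Theta<1$ implies regularity there.
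\end{rem}

Our starting point is the description of boundary singularities by Chang and Kang \cite{CK}, which builds on \cite{Kang} and \cite{SS}. They split a Stokes flow near a wall into a harmonic flow, a one-dimensional heat layer and a milder remainder. A pressure that is rough in time makes the normal derivative of the layer singular, but the layer remains smooth in the tangential variables. In \cite{CK} this structure yields counterexamples. Here it yields an estimate. Vortex lines run along the layer, so the derivative of $\om$ in its own direction does not see the worst singularity. Indeed, Proposition \ref{prop-layer} shows that $(\om\cdot\na)\om$ is integrable up to the wall near a regular point, uniformly in time.

This lets us bound the flux of $|\om|$ at each fixed time from $\dv\om=0$, without estimating the production of vorticity at the wall. Under a cone condition, a vortex line can turn back only where $|\om|$ is small. We show that the total flux that turns back is bounded, so the flux near $x_0$ is controlled by the flux through a distant shell of regular points. The idea that a flux bound leads to a Type I bound comes from \cite{LRT}, where the flux is estimated by means of the vorticity equation. The final reduction to two-dimensional fields follows \cite{GM} and \cite{BP}.

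Section \ref{sec-prelim} collects the known results that we use. Section \ref{sec-layer} contains the estimates in the boundary layer. Theorems \ref{thm-cone}, \ref{thm-local} and \ref{thm-global} are proved, in this order, in Sections \ref{sec-cone}, \ref{sec-local} and \ref{sec-global}. The appendix gives the example of Remark \ref{rem-example}.

\section{Preliminaries}\label{sec-prelim}

Constants $c$ depend only on $\Om$ and on fixed exponents and ratios of radii. Constants $C$ may depend on further parameters, which will be indicated. Let $\varrho$ be the distance to $\pa\Om$. We fix a small $r_0=r_0(\Om)\le1$, such that in particular $\varrho$ is smooth on $\overline\Om\cap\{\varrho\le4r_0\}$.

Rescaling about $(x,t)$ with radius $r\le r_0$ means passing to
\[
v(y,s)=r\,u(x+ry,t+r^2s),\qquad \pi(y,s)=r^2p(x+ry,t+r^2s)
\]
in the domain $(\Om-x)/r$. In these variables we write $\Om_\theta$ and $Q_\theta$ for the sets of radius $\theta$ centred at the origin, and
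\[
\|g\|_{m,\theta}=\|g\|_{L^{3/2}_sL^m_y(Q_\theta)}.
\]
The pair $(x,r)$ is called admissible if $x\in\pa\Om$ or $B_r(x)\subset\Om$. Rescaling flattens the boundary, so the constants in the Sobolev and Poincar\'e inequalities on $\Om_\theta$ are uniform over admissible pairs.

We need two estimates for the Stokes system
\begin{equation}\label{Stokes}
v_s-\Delta v+\na\pi=F,\qquad\dv v=0.
\end{equation}

\begin{prop}[\cite{GS,Sol}]\label{prop-max}
Let $1<q,l<\infty$, let $I$ be a bounded interval, and let $F\in L^q(I;L^l(\Om))$. Then \eqref{Stokes} has a unique solution in $\Om\times I$ with zero initial and boundary values such that
\[
\big\||v_s|+|\na^2v|+|\na\pi|\big\|_{L^q(I;L^l(\Om))}\le c\|F\|_{L^q(I;L^l(\Om))}.
\]
The constant is independent of $I$, and therefore is unchanged when $\Om$ is dilated.
\end{prop}

\begin{prop}\label{prop-loc}
Let $1<l\le m<\infty$ and $0<\theta<\theta'\le1$, and rescale about an admissible pair. Suppose that $(v,\pi)$ solves \eqref{Stokes} in $Q_{\theta'}$, that $v$ vanishes on the part of the wall in $B_{\theta'}$, and that $v_s,\na^2v,\na\pi\in L^{3/2}_sL^l_y$ on each time interval ending before $s=0$. Then, for any function $\bar\pi$ of time,
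\begin{multline*}
\|v_s\|_{m,\theta}+\|\na^2v\|_{m,\theta}+\|\na\pi\|_{m,\theta}\\
\le c\big(\|F\|_{m,\theta'}+\|v\|_{l,\theta'}+\|\na v\|_{l,\theta'}+\|\pi-\bar\pi\|_{l,\theta'}\big).
\end{multline*}
\end{prop}

This is due to Seregin \cite{S00} for a flat boundary; see also \cite{CK}. For curved boundaries, with uniform constants, see \cite{SSS} and \cite[Section 2]{VY}. We combine it with the parabolic embedding (see \cite{S00})
\begin{equation}\label{embed}
\sup_{-\theta^2<s<0}\|v(s)\|_{C^{5/8}(\overline{\Om_\theta})}\le c\big(\|v_s\|_{100,\theta}+\|\na^2v\|_{100,\theta}+\|v\|_{100,\theta}\big),
\end{equation}
which holds because $\frac58<2-\frac43-\frac3{100}$.

For a rescaled local solution and $0<\theta<1$, the local energy identity gives
\begin{equation}\label{LEI}
\sup_{-\theta^2<s<0}\int_{\Om_\theta}|v|^2+\int_{Q_\theta}|\na v|^2\le c\int_{Q_1}\big(|v|^2+|v|^3+|v||\pi-\bar\pi|\big).
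\end{equation}
By \eqref{LEI} and Proposition \ref{prop-loc}, a local solution is a suitable weak solution up to the boundary in any smaller cylinder. Partial regularity theory therefore applies to it. See \cite{CKN,Lin} for the interior, \cite{S02} for a flat boundary, and \cite{SSS,AB} for a curved boundary.

\begin{prop}\label{prop-eps}
There is $\ep_0=\ep_0(\Om)>0$ such that the following holds for every local solution.
\begin{itemize}
\item[(1)] Let $x\in\overline\Om$, $t\le T$, $r\le r_0$ and $Q_r(x,t)\subset Q_{R_0}(x_0,T)$. If
\[
\frac1{r^2}\int_{Q_r(x,t)}\big(|u|^3+|p-\bar p|^{3/2}\big)\le\ep_0
\]
for some function $\bar p$ of time, then $|u|\le c/r$ in $Q_{r/2}(x,t)$.
\item[(2)] The points of $\overline\Om\cap B_{R_0}(x_0)$ that are not regular form a relatively closed set of one-dimensional Hausdorff measure zero.
\end{itemize}
\end{prop}

Finally, we recall Serrin's interior estimate \cite{Serrin}. It follows from the vorticity equation and involves no bound on the pressure.

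\begin{prop}\label{prop-int}
Let $v$ be a smooth solution of \eqref{NS} in $B_1\times(-1,0]$ with $|v|\le a\le L$. Then $|\na^kv|\le C(k,L)\,a$ in $B_{1/2}\times(-\frac14,0]$ for every $k\ge0$.
\end{prop}

\section{Vorticity in the boundary layer}\label{sec-layer}

In this section $(u,p)$ is a local solution. We fix $x\in\overline\Om$, $t<T$ and $r\le r_0$ with $Q_r(x,t)\subset Q_{R_0}(x_0,T)$, and assume that
\begin{equation}\label{good}
r|u|\le L\quad\text{in }Q_r(x,t),\qquad \frac1{r^2}\int_{Q_r(x,t)}|p|^{3/2}\le L.
\end{equation}
Let $(v,\pi)$ be the rescaled solution and $w=\curl v$. Let $d(y)$ be the minimum of $1$ and the distance from $y$ to the rescaled boundary.

\begin{prop}\label{prop-layer}
Under \eqref{good} we have, in $\Om_{1/2}$ at time $s=0$,
\begin{align}
|\na^kw|&\le C(k,L)\,d^{-\frac38-k},\qquad k\ge0,\label{iso}\\
|(w\cdot\na)w|&\le C(L)\,d^{-\frac45}.\label{aniso}
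\end{align}
\end{prop}

\begin{proof}
Fix $y_0\in\Om_{1/2}$ and write $d_0=d(y_0)$. If $d_0\ge1/64$, both bounds follow from Proposition \ref{prop-int}. Suppose that $d_0<1/64$, and move the origin to the boundary point nearest to $y_0$. In the new coordinates, \eqref{good} and \eqref{LEI} bound $\|v\|_{L^\infty}$, $\|\na v\|_{L^2}$ and $\|\pi\|_{L^{3/2}}$ on $Q_{1/4}$. All constants below depend only on $L$, $\Om$ and the number of derivatives.

\emph{Step 1: the velocity.} Put $F=-(v\cdot\na)v$, so that $|F|\le L|\na v|$. We apply Proposition \ref{prop-loc} three times on decreasing cylinders, with $l=3/2$. Taking $m=2$ gives $\na v\in L^{3/2}_sL^6_y$. Taking $m=6$ then gives $\na v\in L^{3/2}_sL^\infty_y$. Taking $m=100$ gives
\begin{equation}\label{v100}
\|v_s\|_{100,1/6}+\|\na^2v\|_{100,1/6}+\|\na\pi\|_{100,1/6}\le C.
\end{equation}
The Gagliardo--Nirenberg inequality $\|\na v\|_{L^{200}}^2\le c\|v\|_{L^\infty}\|v\|_{W^{2,100}}$ now yields
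\begin{equation}\label{F100}
\|F\|_{100,1/6}+\|\na F\|_{100,1/6}\le C.
\end{equation}

\emph{Step 2: the tangential derivatives.} Let $n=\na d$ and $X_i=e_i\times n$ for $i=1,2,3$, where $e_i$ are the coordinate vectors. These fields have bounded derivatives of all orders on $\Om_{1/4}$. Each $X_i$ is divergence free and tangent to the wall, and
\begin{equation}\label{frame}
\sum_iX_i\otimes X_i=I-n\otimes n,\qquad w\cdot n=\sum_iX_i\cdot\na v_i.
\end{equation}
Let $X$ be one of the $X_i$, and put $V=(X\cdot\na)v-(v\cdot\na)X$. This is the Lie bracket of two divergence free fields, so $\dv V=0$. Also $V=0$ on the wall. Taking the bracket of $X$ with \eqref{Stokes}, we find
\[
V_s-\Delta V+\na(X\cdot\na\pi)=F_X,
\]
where
\[
|F_X|\le c\big(|\na F|+|F|+|\na^2v|+|\na v|+|v|+|\na\pi|\big).
\]
By \eqref{v100} and \eqref{F100}, the functions $F_X$, $V$, $\na V$ and $X\cdot\na\pi$ are bounded in the norm $\|\cdot\|_{100,1/6}$. We apply Proposition \ref{prop-loc} to $V$ with $l=m=100$, and then \eqref{embed} to both $v$ and $V$. This gives
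\begin{equation}\label{holder}
\sup_{-1/64<s\le0}\Big(\|v(s)\|_{C^{5/8}(\overline{\Om_{1/8}})}+\|(X\cdot\na)v(s)\|_{C^{5/8}(\overline{\Om_{1/8}})}\Big)\le C.
\end{equation}

\emph{Step 3: pointwise bounds.} Both $v$ and $g=(X\cdot\na)v$ vanish at the origin. Hence \eqref{holder} gives
\[
|v|+|g|\le Cd_0^{5/8}\qquad\text{in }B_{d_0/2}(y_0)\times(-d_0^2/4,0].
\]
We rescale this cylinder and use Proposition \ref{prop-int}. At time $s=0$ we obtain
\[
|\na^kv|\le Cd_0^{5/8-k}\qquad\text{in }B_{d_0/4}(y_0),
\]
which proves \eqref{iso}. In the same ball $|\na^{20}g|\le Cd_0^{5/8-21}$. By interpolation,
\[
\|\na g\|_{L^\infty}\le cd_0^{-1}\|g\|_{L^\infty}+c\|g\|_{L^\infty}^{19/20}\|\na^{20}g\|_{L^\infty}^{1/20}\le Cd_0^{\frac58-\frac{21}{20}}.
\]
Since $|(X\cdot\na)w|\le c(|\na g|+|\na v|)$, the same bound holds for $(X\cdot\na)w$. Moreover $|w\cdot n|\le Cd_0^{5/8}$ by \eqref{frame}. Using \eqref{frame} once more, we conclude that at $y_0$
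\begin{align*}
|(w\cdot\na)w|&\le|w\cdot n||\na w|+|w|\sum_i|(X_i\cdot\na)w|\\
&\le Cd_0^{\frac58}d_0^{-\frac{11}8}+Cd_0^{-\frac38}d_0^{\frac58-\frac{21}{20}}\le Cd_0^{-\frac45}.\qedhere
\end{align*}
\end{proof}

Estimate \eqref{iso} alone would give the non-integrable bound $d^{-7/4}$ in \eqref{aniso}. The gain comes from the tangential regularity of the layer.

The next lemma limits how often a smooth function can cross a thin strip. The argument is the usual one for quantitative Sard theorems; compare \cite{YC}.

\begin{lemm}\label{lem-1d}
Let $k\ge2$, let $I$ be an interval of length $l$, and let $|f^{(k)}|\le A$ on $I$. Then for every $\mu>0$
\[
\frac1\mu\int_{I\cap\{|f|<\mu\}}|f'|\le4k\Big(1+l\,(A/\mu)^{1/k}\Big).
\]
\end{lemm}

\begin{proof}
Divide $I$ into at most $1+l(A/\mu)^{1/k}$ intervals of a common length $h\le(\mu/A)^{1/k}$. On each of them a Taylor polynomial $P$ of degree at most $k-1$ satisfies $|f-P|\le\mu$ and $|f'-P'|\le\mu/h$. The polynomial has at most $k-1$ intervals of monotonicity. So each interval contributes at most
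\[
\mu+\int_{\{|P|<2\mu\}}|P'|\le\mu+4\mu(k-1).\qedhere
\]
\end{proof}

Fix a smooth, odd, nondecreasing function $\beta$ on $\R$ with $\beta=1$ on $[1,\infty)$. Given a unit vector $e$ and $M>0$, put
\begin{equation}\label{defb}
b=\beta(\om\cdot e/M).
\end{equation}
The field $b\,\om$ is the vorticity reoriented along $e$. Its divergence $\om\cdot\na b$ measures the flux that turns back.

\begin{lemm}\label{lem-turn}
Assume \eqref{good} and $Mr^2\le1$. Suppose that for some $\Lambda\ge1$, in $\Om_r(x)$ at time $t$,
\begin{equation}\label{cone}
|\om|\le\Lambda|\om\cdot e|\qquad\text{wherever }|\om|>M.
\end{equation}
Then at time $t$
\[
\int_{\Om_{r/4}(x)}|\om\cdot\na b|\le C(L,\Lambda)\,(Mr^2)^{9/10}.
\]
\end{lemm}

\begin{proof}
The integral is invariant under rescaling. We therefore estimate the integral of $|w\cdot\na b|$ over $\Om_{1/4}$, where now $b=\beta(w\cdot e/\mu)$ and $\mu=Mr^2$. Put $\delta=\mu^{10}$.

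Near the wall we use $|w\cdot\na b|\le c\mu^{-1}|(w\cdot\na)w|$. By \eqref{aniso},
\begin{equation}\label{near}
\int_{\Om_{1/4}\cap\{d<\delta\}}|w\cdot\na b|\le C\mu^{-1}\delta^{1/5}=C\mu.
\end{equation}

Away from the wall we use \eqref{cone}. At points where $\na b\ne0$ we have $|w\cdot e|<\mu$, and hence $|w|\le\Lambda\mu$. Thus $|w\cdot\na b|\le\Lambda\mu|\na b|$. Cover $\Om_{1/4}\cap\{d\ge\delta\}$ by dyadic Whitney cubes contained in $\Om_{1/2}$. On a cube $D$ of side $l$ the function $d$ is comparable to $l$. Only sides with $\delta/c\le l\le1$ occur, and there are at most $cl^{-2}$ cubes of side $l$.

Take $k=110$. By \eqref{iso}, $|\na^kw|\le Cl^{-1-k}$ on $D$. We apply Lemma \ref{lem-1d} to $f=w\cdot e$ on the segments in $D$ parallel to the coordinate axes, and obtain
\[
\int_D|\na b|\le Cl^2\big(1+(l\mu)^{-1/k}\big)\le Cl^2(l\mu)^{-1/k}.
\]
Summing over the cubes gives
\begin{equation}\label{far}
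\int_{\Om_{1/4}\cap\{d\ge\delta\}}|w\cdot\na b|\le C\mu(\delta\mu)^{-1/k}=C\mu^{9/10}.
\end{equation}
Since $\mu\le1$, the lemma follows from \eqref{near} and \eqref{far}.
\end{proof}

\section{Proof of Theorem \ref{thm-cone}}\label{sec-cone}

Since $\Theta<1$, there are $R\le R_0/2$ and $\vartheta<1$ such that the supremum in the definition of $\Theta$ is at most $\vartheta$ for this $R$. Put $M=1/R$ and $\Lambda=(1-\vartheta^2)^{-1/2}$. For $t\in(T-R^2,T)$, let $e=e(t)$ be the value of $\xi(\cdot,t)$ at some point of $\Om_R(x_0)$ where $|\om|>M$. If there is no such point, let $e(t)$ be any unit vector. Then \eqref{cone} holds in $\Om_R(x_0)$. No regularity of $e(t)$ in time will be needed.

In this section $C$ may depend on the solution and on $x_0$, but not on $t$, $e$ or the small radius $r$.

\subsection{The flux of vorticity}
We work at a fixed time $t$ and define $b$ by \eqref{defb}. We first claim that
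\begin{equation}\label{turn}
\int_{\Om_{R/2}(x_0)}|\om\cdot\na b|\,dx\le C,\qquad T-R^2/2<t<T.
\end{equation}

The function $G=|u|^{10/3}+|p|^{5/3}$ is integrable on $Q_R(x_0,T)$. Call a cylinder $Q_r(x,t)$ good if
\[
r^{-5/3}\int_{Q_r(x,t)}G\le\ep_1.
\]
Choose $\ep_1=\ep_1(\Om)$ small. By H\"older's inequality and Proposition \ref{prop-eps}(1), a good cylinder of radius $r\le r_0$ then satisfies \eqref{good} with $r/2$ in place of $r$, and with $L=L(\Om)$.

Fix $r_1\le\min(r_0,R/8)$ with $Mr_1^2\le1$. For $x\in\Om_{R/2}(x_0)$, let $r(x)$ be the largest number $2^{-j}r_1$, $j\ge0$, for which the cylinder at $(x,t)$ is good. It exists because the solution is smooth at time $t$. For each $r=2^{-j}r_1$, choose a maximal $r/8$-separated subset of $\{x:r(x)=r\}$, and let $N(r)$ be its cardinality. The balls of radius $r/8$ about the chosen points, over all $j$, cover $\Om_{R/2}(x_0)$.

If $r<r_1$, the cylinders of radius $2r$ about the chosen points are not good, and they have bounded overlap. Hence
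\[
N(r)\le c\,\ep_1^{-1}r^{-5/3}\int_{Q_R(x_0,T)}G\le Cr^{-5/3}.
\]
This is the counting argument of \cite{RS}. Also $N(r_1)\le C$. By Lemma \ref{lem-turn}, each ball of radius $r/8$ contributes at most $Cr^{9/5}$ to the integral in \eqref{turn}. Since $9/5>5/3$, the sum over $j$ converges, and \eqref{turn} follows.

Next we choose a shell of regular points. By Proposition \ref{prop-eps}(2), the distances from $x_0$ to the non-regular points of $\overline\Om\cap\overline B_{R/2}(x_0)$ form a closed null set. So there are $0<R'<R''<R/2$ such that all points of
\[
S=\overline\Om\cap\{R'\le|x-x_0|\le R''\}
\]
are regular. By compactness, \eqref{good} holds with one fixed pair $r,L$ for all $x\in S$ and all $t<T$ close to $T$. Then \eqref{iso} with $k=0$ gives $|\om|\le C(1+\varrho^{-3/8})$ on $S$. Thus there is $\tau\in(0,R^2/2)$ such that
\begin{equation}\label{shell}
\|u(t)\|_{L^\infty(S)}+\|\om(t)\|_{L^1(S)}\le C,\qquad T-\tau<t<T.
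\end{equation}

Let $\chi\in C_c^\infty(B_{R''}(x_0))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{R'}(x_0)$. For $a\in\R$ and $r>0$ put
\[
h(x)=\max\Big\{-1,\min\Big\{1,\frac{x\cdot e-a}r\Big\}\Big\}.
\]
We have $\dv\om=0$, and $\om$ is tangent to $\pa\Om$ by \eqref{BC}. Therefore $\int_\Om\dv(\chi hb\,\om)=0$, that is,
\[
\frac1r\int_{\Om\cap\{|x\cdot e-a|<r\}}\chi\,b\,\om\cdot e=-\int_\Om\chi h\,\om\cdot\na b-\int_\Om hb\,\om\cdot\na\chi.
\]
The right side is bounded by \eqref{turn} and \eqref{shell}. On the left, \eqref{cone} gives
\[
b\,\om\cdot e\ge|\om\cdot e|-M\ge\Lambda^{-1}|\om|-2M.
\]
The slab meets the support of $\chi$ in a set of measure at most $Cr$. Every ball of radius $r$ lies in such a slab, so
\begin{equation}\label{morrey}
\int_{\Om\cap B_r(x)}\chi|\om(\cdot,t)|\le Cr\qquad\text{for all }x\in\R^3,\ r>0,\ T-\tau<t<T.
\end{equation}
This proves \eqref{flux} for any $R_1\le\min(R',\sqrt\tau)$.

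\subsection{The scaled energy}
We decrease $R_1$ so that $(x_0,R_1)$ is admissible. The first step is the bound
\begin{equation}\label{umorrey}
\int_{\Om_r(x_0)}|u(x,t)|^{9/5}\,dx\le Cr^{6/5},\qquad 0<r\le R_1,\quad T-\tau<t<T.
\end{equation}

Extend $u$ and $\om$ by zero outside $\Om$. By \eqref{BC}, $\chi u\in H^1(\R^3)$, with
\[
\curl(\chi u)=\chi\om+\na\chi\times u,\qquad\dv(\chi u)=\na\chi\cdot u.
\]
Put $g=\chi|\om|$. The Biot--Savart formula and \eqref{shell} give
\[
|\chi u(x)|\le C+c\int\frac{g(y)}{|x-y|^2}\,dy.
\]
Let $x\in B_r(x_0)$. By \eqref{morrey} and a dyadic decomposition, the part of the integral outside $B_{2r}(x_0)$ is at most $C/r$. For the remaining part, H\"older's inequality gives
\[
\Big(\int_{B_{2r}(x_0)}\frac{g\,dy}{|x-y|^2}\Big)^{9/5}\le\Big(\int_{B_{2r}(x_0)}\frac{g\,dy}{|x-y|^{7/8}}\Big)^{4/5}\int_{B_{2r}(x_0)}\frac{g\,dy}{|x-y|^{29/10}}.
\]
By \eqref{morrey}, the first factor on the right is at most $Cr^{1/10}$. The integral of the second factor over $x\in B_r(x_0)$ is at most $Cr^{11/10}$. This proves \eqref{umorrey}.

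We now pass from \eqref{umorrey} to \eqref{typeI} by an iteration of a known type; compare \cite{GKT,SZ}. Put
\[
\calU(r)=\Big(\frac1{r^2}\int_{Q_r(x_0,T)}|u|^3\Big)^{1/3}.
\]
Rescale about $(x_0,T)$ with radius $r\le R_1$. On $Q_1$ we have
\[
\|v\|_{L^\infty_sL^{9/5}_y}\le C,\qquad\|v\|_{L^2_sL^6_y}+\|\na v\|_{L^2}\le c\,\calE(r)^{1/2}.
\]
We interpolate, using
\[
\|v\|_{L^3}\le\|v\|_{L^{9/5}}^{3/7}\|v\|_{L^6}^{4/7},\qquad\|v\|_{L^{54/23}}\le\|v\|_{L^{9/5}}^{2/3}\|v\|_{L^6}^{1/3}.
\]
For $F=-(v\cdot\na)v$ this yields
\begin{equation}\label{interp}
\calU(r)\le C\calE(r)^{2/7},\qquad\|F\|_{27/25,\,1}\le\|v\|_{L^6_sL^{54/23}_y}\|\na v\|_{L^2}\le C\calE(r)^{2/3}.
\end{equation}
By \eqref{LEI},
\begin{equation}\label{E-half}
\calE(r/2)\le c\big(\calU(r)^2+\calU(r)^3+\calU(r)\calP(r)\big).
\end{equation}

To estimate the pressure, let $(v_1,\pi_1)$ be the solution given by Proposition \ref{prop-max} in the rescaled domain, with $I=(-1,0)$, $q=3/2$, $l=27/25$ and force $F1_{Q_1}$. Normalize $\pi_1$ to have mean zero on $\Om_1$. The Sobolev inequality and interpolation give
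\[
\|v_1\|_{l,1}+\|\na v_1\|_{l,1}+\|\pi_1\|_{L^{3/2}(Q_1)}\le c\|F\|_{l,1}.
\]
The pair $(v-v_1,\pi_2)$, with $\pi_2=\pi-\pi_1$, solves \eqref{Stokes} in $Q_1$ with zero force. By Proposition \ref{prop-loc},
\[
\|\na\pi_2\|_{9/2,\,1/2}\le c\big(\calE(r)^{1/2}+\calP(r)+\|F\|_{l,1}\big).
\]
For $\theta\le1/4$, the Poincar\'e and H\"older inequalities bound the $L^{3/2}(Q_\theta)$ norm of $\pi_2$ minus its mean over $\Om_\theta$ by $c\,\theta^{7/3}\|\na\pi_2\|_{9/2,1/2}$. Together with \eqref{interp}, this gives
\begin{equation}\label{P-decay}
\calP(\theta r)\le c\,\theta\,\calP(r)+C\theta^{-4/3}\big(\calE(r)^{1/2}+\calE(r)^{2/3}\big).
\end{equation}

Set $Y=\calE+\calP^{10/7}$, and note that $\calE(\theta r)\le\theta^{-1}\calE(r/2)$. From \eqref{interp}, \eqref{E-half} and \eqref{P-decay} we obtain
\[
Y(\theta r)\le c\,\theta\,Y(r)+C(\theta)\big(1+Y(r)\big)^{69/70}.
\]
The largest exponent, $\frac27+\frac7{10}=\frac{69}{70}$, comes from the term $\calU\calP$. Fix $\theta$ with $c\theta\le1/4$. Young's inequality then gives
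\[
Y(\theta r)\le\tfrac12Y(r)+C.
\]
Since $Y(R_1)<\infty$, the numbers $Y(\theta^jR_1)$ are bounded. Intermediate radii are handled by inclusion of cylinders. This proves \eqref{typeI} and Theorem \ref{thm-cone}.\qed

\section{Proof of Theorem \ref{thm-local}}\label{sec-local}

Since $\Theta=0$, all the estimates of Section \ref{sec-cone} are available. It suffices to show that
\begin{equation}\label{goal}
\liminf_{r\to0}\calU(r)=0.
\end{equation}
Indeed, suppose that $\calU(r)\le\ep\le1$ for some $r\le R_1$. Then \eqref{E-half} and \eqref{typeI} give $\calE(r/2)\le C\ep$. By \eqref{P-decay},
\[
\calP(\theta r/2)\le c\,\theta K+C\theta^{-4/3}\ep^{1/2},\qquad\calU(\theta r/2)\le c\,\theta^{-2/3}\ep.
\]
Choosing first $\theta$ and then $\ep$ small, we can apply Proposition \ref{prop-eps}(1) in $Q_{\theta r/2}(x_0,T)$. Hence $x_0$ is regular.

\emph{Step 1: a limit field.} Take $r_k\to0$ and put
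\[
u_k(y,s)=r_ku(x_0+r_ky,T+r_k^2s),
\]
extended by zero outside the rescaled domain. By \eqref{BC}, the extension is locally in $H^1$ and divergence free, and its curl $\om_k$ is the zero extension of the rescaled vorticity. Write $Z_\rho=B_\rho\times(-\rho^2,0)$. By Theorem \ref{thm-cone}, for each $\rho>0$ and all large $k$,
\begin{equation}\label{uk}
\sup_{-\rho^2<s<0}\int_{B_\rho}\big(|u_k|^2+|\om_k|\big)\,dy+\int_{Z_\rho}|\na u_k|^2\le2K\rho.
\end{equation}
In particular $u_k$ is bounded in $L^{10/3}(Z_\rho)$.

The rescaled domains converge to $\R^3$ or to a half-space. On any ball compactly contained in the limit domain, the equation and \eqref{typeI} bound $\pa_su_k$ in $L^{3/2}(-\rho^2,0;W^{-1,3/2})$. On any ball at positive distance from the limit domain, $u_k$ is eventually zero. The Aubin--Lions lemma and the $L^{10/3}$ bound therefore give a subsequence such that
\[
u_k\to U\quad\text{in }L^3(Z_\rho)\text{ for every }\rho.
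\]
We may also assume that $u_k(s)\to U(s)$ in $L^3_{\rm loc}(\R^3)$ for almost every $s<0$. The limit is divergence free and satisfies
\begin{equation}\label{Ubound}
\operatorname*{ess\,sup}_{-\rho^2<s<0}\int_{B_\rho}|U|^2\le2K\rho,\qquad\int_{Z_\rho}|\na U|^2\le2K\rho.
\end{equation}

\emph{Step 2: the limit is two-dimensional at almost every time.} Fix $s$ such that $u_k(s)\to U(s)$ and $U(s)\in H^1_{\rm loc}$. Let $j\ge1$. Since $\Theta=0$, there is $R_j>0$ with the following property. For each $t\in(T-R_j^2,T)$ there is a unit vector $e$ such that
\[
|\om\times e|\le j^{-1}|\om|+R_j^{-1}\qquad\text{in }\Om_{R_j}(x_0).
\]
So for large $k$ there is a unit vector $e_{j,k}$ such that
\[
|\om_k(s)\times e_{j,k}|\le j^{-1}|\om_k(s)|+r_k^2R_j^{-1}\qquad\text{in }B_{R_j/r_k}.
\]
Along a subsequence in $k$, the vectors $e_{j,k}$ converge to some $e_j$. By \eqref{uk} and lower semicontinuity,
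\[
\int_{B_\rho}|\curl U(s)\times e_j|\le2K\rho/j\qquad\text{for }\rho^2>|s|.
\]
Let $e=e(s)$ be a limit point of $(e_j)$. Then $\curl U(s)\times e=0$ in $\R^3$.

Since $\curl U(s)$ is divergence free and parallel to $e$, it is constant in the direction $e$. Hence $(e\cdot\na)U(s)$ is both curl free and divergence free, and so it is harmonic in $\R^3$. The mean value property and \eqref{Ubound} bound its value at any fixed point by $C\rho^{-2}$ for all large $\rho$. Therefore
\[
(e\cdot\na)U(s)=0.
\]

\emph{Step 3: conclusion.} Define
\[
A(s)=\int_{e(s)^\perp}|U(s)|^2,\qquad D(s)=\int_{e(s)^\perp}|\na U(s)|^2,
\]
where the integrals are over the plane orthogonal to $e(s)$. By Step 2,
\[
\frac1{2\rho}\int_{B_\rho}|\na U(s)|^2=\int_{e(s)^\perp}\Big(1-\frac{|y|^2}{\rho^2}\Big)_+^{1/2}|\na U(s)|^2,
\]
and this increases to $D(s)$ as $\rho\to\infty$. The same holds for $A(s)$. Thus $A$ and $D$ are measurable, and \eqref{Ubound} and monotone convergence give
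\[
A(s)\le K\quad\text{for almost every }s,\qquad\int_{-\infty}^0D(s)\,ds\le K.
\]
Ladyzhenskaya's inequality in the plane $e(s)^\perp$ yields $\int_{B_\rho}|U(s)|^4\le c\rho A(s)D(s)$. By H\"older's inequality,
\[
\frac1{\rho^2}\int_{Z_\rho}|U|^3\le c\Big(\frac1\rho\int_{Z_\rho}|U|^4\Big)^{3/4}\le c\Big(K\int_{-\rho^2}^0D(s)\,ds\Big)^{3/4}.
\]
The right side tends to zero as $\rho\to0$. For fixed $\rho$, the left side is the limit of $\calU(\rho r_k)^3$ as $k\to\infty$. This proves \eqref{goal} and Theorem \ref{thm-local}.\qed

\section{Proof of Theorem \ref{thm-global}}\label{sec-global}

The energy identity gives $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0)$. Hence
\[
u\in L^{10/3}(\Om\times(0,T)),\qquad(u\cdot\na)u\in L^{5/3}(0,T;L^{15/14}(\Om)).
\]
Write $u$ as the sum of the Stokes flow with initial value $u(0)\in H^1_0$ and the Stokes flow with zero initial value and force $-(u\cdot\na)u$. The $L^2$ theory for the first and Proposition \ref{prop-max} for the second give
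\begin{equation}\label{pglobal}
\na p\in L^2(\Om\times(0,T))+L^{5/3}(0,T;L^{15/14}(\Om)).
\end{equation}
By the Sobolev--Poincar\'e inequality, after subtracting a function of time, $p\in L^{5/3}$ in a cylinder about any given point $(x_0,T)$ with $x_0\in\overline\Om$. So $(u,p)$ is a local solution at each such point. Condition \eqref{CF} gives $\Theta=0$, and by Theorem \ref{thm-local} every point of $\overline\Om$ is regular.

If $\Om$ is bounded, compactness shows that $u$ is bounded in $\Om\times(T-\tau,T)$ for some $\tau>0$. If $\Om=\R^3_+$, fix $r\le r_0$ with $r^2<T$. By \eqref{pglobal} and $u\in L^{10/3}$, the quantity in Proposition \ref{prop-eps}(1) at $(x,T)$, with $\bar p$ the mean of $p$ over $\Om_r(x)$, tends to zero as $|x|\to\infty$. Thus $u$ is bounded near time $T$ outside a compact set, and the same conclusion follows.

Finally, testing \eqref{NS} with the Stokes operator applied to $u$ gives
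\[
\frac d{dt}\|\na u\|_{L^2}^2\le\|u\|_{L^\infty}^2\|\na u\|_{L^2}^2.
\]
So $\|u(t)\|_{H^1}$ stays bounded as $t\to T$. The local existence theorem in $H^1_0$ extends $u$ beyond $T$.\qed

\appendix

\section{The example in Remark \ref{rem-example}}\label{app}

Take $\Om=\R^3_+$, $x_0=0$ and $T=0$. Following \cite{SS}, for $-1<t<0$ put $f(t)=|t|^{-5/9}$ and
\begin{gather*}
u=(W(x_3,t),0,0),\qquad p=-f(t)x_1,\\
W(x_3,t)=\int_{-1}^tf(s)\operatorname{erf}\Big(\frac{x_3}{2\sqrt{t-s}}\Big)ds.
\end{gather*}
Then $W_t-\pa_3^2W=f$ and $W(0,t)=0$. Hence $(u,p)$ is a smooth solution of \eqref{NS}--\eqref{BC} for $-1<t<0$.

We have $f\in L^{5/3}(-1,0)$ and $|W|\le\|f\|_{L^1}$. Moreover
\[
\|\pa_3W(\cdot,t)\|_{L^2(0,\infty)}\le c\int_{-1}^t|s|^{-5/9}(t-s)^{-1/4}\,ds\le C.
\]
So $(u,p)$ is a local solution at the origin. Its vorticity is $(0,\pa_3W,0)$, and therefore $\Theta=0$. On the other hand,
\[
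\pa_3W(0,t)=\frac1{\sqrt\pi}\int_{-1}^t|s|^{-5/9}(t-s)^{-1/2}\,ds\longrightarrow\infty\qquad\text{as }t\to0.
\]

\end{document}
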